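\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\PD}{\mathrm{PD}}

\title{Rigidity of Lagrangian skeleta of smooth divisor complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the skeleton of the complement of a symplectic hyperplane section in an arbitrary closed integral symplectic manifold of dimension $2n$. If the degree is at least $2$, no symplectomorphism displaces the skeleton. If the degree is at least $n+1$, the skeleton meets every heavy set, is $SH$-full over $\bbQ$, and is not stably displaceable. No relation between the first Chern class and the symplectic class is assumed. The proof rescales Floer cylinders in the direction normal to the divisor, using almost complex structures like those of Daemi and Fukaya, and takes place in an action window too short to contain a holomorphic sphere.
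\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed symplectic manifold with integral symplectic class contains symplectic hypersurfaces dual to all large multiples of that class \cite{Do}. Such a hypersurface decomposes the manifold into a standard disc bundle and a compact set, the \emph{skeleton}, which for Donaldson's hypersurfaces can be taken to be an isotropic complex \cite{Bi,Gi}. Biran discovered that skeleta obstruct symplectic embeddings of balls \cite{Bi}. A basic problem since then has been whether they also share the intersection properties of Lagrangians with non-zero Floer homology \cite{BC,EP,TV,BSV}.

Skeleta are usually too singular for Lagrangian Floer theory. The general answers to this problem have come instead from Hamiltonian Floer theory, under assumptions which tie the index of a holomorphic curve to its area. In this paper we treat all closed integral symplectic manifolds.

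\subsection{Statement of Results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ such that $[\omega]$ is integral.

\begin{definition}
A \emph{polarization of degree $k$} is a closed codimension two symplectic submanifold $\Sigma$ such that $\PD[\Sigma]\in H^2(M;\bbZ)$ is $k$ times an integral lift of $[\omega]$. For a field $\bbF$, let $m_\bbF(\Sigma)$ be the least $m$ such that $\PD[\Sigma]^m=0$ in $H^*(M;\bbF)$.
\end{definition}

We always have $m_\bbF(\Sigma)\le n+1$. If the characteristic of $\bbF$ divides $k$, then $m_\bbF(\Sigma)=1$.

Put $\kappa=1/k$. Let $\pi:N\to\Sigma$ be the normal bundle, with a Hermitian metric and a unitary connection. Let $\alpha$ be minus the angular form of the connection, normalized to have period one on the fibers, and assume that $d\alpha=k\,\pi^*\omega|_\Sigma$. Let $r$ be $\kappa$ minus the area of the fiber disc of radius $|x|$. The \emph{standard disc bundle} is $\{r>0\}\subset N$, with the symplectic form that extends $d(r\alpha)$ over the zero section.

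\begin{definition}
A \emph{skeleton} of $\Sigma$ is the complement $K$ of the image of a symplectic embedding of the standard disc bundle into $M$ which extends the inclusion of $\Sigma$.
\end{definition}

Skeleta always exist. In the K\"ahler case this is Biran's decomposition \cite{Bi}. In general one takes the core of the Liouville structure on $M\setminus\Sigma$ given by \cite[Lemma 2.1]{Op} or \cite[Lemma 2.2]{DL}. We extend $r$ by zero over $K$. The sets $\{r\le\delta\}$ then form a basis of neighborhoods of $K$.

\begin{introthm}\label{A}
Let $K$ and $K'$ be skeleta of polarizations $\Sigma$ and $\Sigma'$ of $(M,\omega)$, of degrees $k$ and $k'$. If
\[
\frac{m_\bbF(\Sigma)}{k}+\frac{m_\bbF(\Sigma')}{k'}\le 1
\]
for some field $\bbF$, then $K\cap K'\neq\emptyset$. In particular, if $k\ge2$, then $\phi(K)\cap K\ne\emptyset$ for every symplectomorphism $\phi$ of $M$.
\end{introthm}

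The next theorem uses the heavy sets of Entov and Polterovich \cite{EP}, whose definition is recalled in Section \ref{sec:proofs}. A compact set is \emph{$SH$-full} if every compact set disjoint from it has zero relative symplectic cohomology over the Novikov field \cite{TV}.

\begin{introthm}\label{B}
Let $K$ be a skeleton of a polarization of degree $k$. Assume one of the following:
\begin{enumerate}
\item[(a)] $k\ge n+1$ and $\bbF=\bbQ$;
\item[(b)] $k\ge2$, $M$ is semipositive, and $\bbF=\bbF_p$ for a prime $p$ dividing $k$.
\end{enumerate}
Then $K$ meets every set which is heavy over $\bbF$. In case {\rm(a)}, $K$ is $SH$-full and is not stably displaceable.
\end{introthm}

Together with \cite{Do,Gi}, Theorem \ref{B} shows that every closed integral symplectic manifold contains an $SH$-full isotropic complex.

Tonkonog and Varolgunes proved $SH$-fullness of skeleta in the Calabi--Yau case \cite{TV}; see \cite{Su} for related results under an index-boundedness assumption. For monotone manifolds, with $c_1=\tau[\omega]$, Borman, Sheridan and Varolgunes proved it when $k\ge\tau$ \cite{BSV}. These works also allow normal crossing divisors. Very recently Jo and Kang treated monotone manifolds with $1<k<\tau$, using coefficients in $\bbZ/k$, and deduced non-displaceability \cite{JK}. Theorems \ref{A} and \ref{B}(a) have no hypothesis on $c_1$. To our knowledge they are new even for projective manifolds.

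The bound $k\ge2$ is sharp, since the skeleton of a hyperplane in $\bbC P^n$ is a point. We prove nothing about degree one. For $2\le k\le n$ we obtain the statement about heavy sets only in the semipositive case, although the Floer-theoretic result behind it, Theorem \ref{C} below, holds for every $M$.

\begin{remark}
Suppose that $M\setminus\Sigma$ is Weinstein and $p\mid k$. By the Lefschetz theorem, a neighborhood of $K$ then carries all of $H_n(M;\bbF_p)$. So if this group is non-zero, the last sentence of Theorem \ref{A} also has a topological proof. There is no such explanation when the group vanishes, for instance for toric manifolds of odd complex dimension. There is none for Theorem \ref{B} in any dimension.
\end{remark}

Section \ref{sec:idea} explains the method. Section \ref{sec:window} sets up Floer cohomology in an action window. Section \ref{sec:rescale} contains the main construction, and Section \ref{sec:proofs} deduces the two theorems.

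\section{Main idea of the proof}\label{sec:idea}

Every non-constant holomorphic sphere in $M$ has area at least one. So for an open interval $I$ of length at most one, the Floer cohomology $HF^I(H)$ generated by the capped orbits with action in $I$ is defined over any field by classical methods. If $H$ is close to zero and $0\in I$, it is $H^*(M;\bbF)$. For larger $H$, continuation gives a map
\[
e_H:H^*(M;\bbF)\to HF^I(H).
\]
Both theorems follow from a vanishing result for this map.

\begin{introthm}\label{C}
Let $K$ be a skeleton of a polarization $\Sigma$ of degree $k$, and suppose that $m=m_\bbF(\Sigma)\le k$. For every neighborhood $U$ of $K$, there are numbers $0<\eta<b<m/k$ and a smooth function $f\ge0$ supported in $U$ with the following property. For every non-degenerate Hamiltonian $H\ge f-\eta$, the map
\[
e_H:H^*(M;\bbF)\to HF^{(-b,\,1-b)}(H)
\]
is zero.
\end{introthm}

Given two disjoint skeleta, Theorem \ref{C} for one of them and its dual for the other contradict a Mayer--Vietoris sequence. The hypothesis of Theorem \ref{A} says exactly that both statements fit into one window of length at most one.

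The proof of Theorem \ref{C} uses the local setting in which Daemi and Fukaya control curves that approach a divisor \cite{DF}. They choose an almost complex structure invariant under the partial $\bbC_*$-action on a tubular neighborhood. Near the divisor a curve is then a holomorphic section of a line bundle, and one may dilate this section without destroying the equation. In \cite{DF} the dilations are by constants, and they produce the levels of the RGW compactification. Here the neighborhood is all of $M\setminus K$, and we dilate by a \emph{function} $g$ on the domain with $m$ simple zeros.

Let $G$ be a Hamiltonian which is large near $K$. Let $G'$ be obtained from it by adding $m$ full rotations of the disc bundle. We count continuation cylinders $u$ from $G$ to $G'$ which meet $\Sigma$ at the zeros of $g$. This defines a map $\Theta$, which can be viewed in two ways.
\begin{itemize}
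\item It is continuation composed with the action of $\PD[\Sigma]^m=0$. So it is null-homotopic.
\item The rescaled map $u/g$ is a Floer cylinder for $G$. So $\Theta$ is triangular with invertible diagonal, after the action is shifted by slightly less than $m/k$.
\end{itemize}
Hence every cocycle becomes exact once the action is allowed to drop by that amount.

Several ingredients have precedents. Ritter identified the Seidel map of the rotation of a negative line bundle with multiplication by its Chern class \cite{Ri}. Reduction modulo a divisor of the degree is used in \cite{BKK,JK}. Filtering by intersection numbers with the divisor is central to \cite{BSV}, and Floer cylinders are compared with meromorphic sections in \cite{DL}. The Mayer--Vietoris argument is due to Varolgunes \cite{Va}, and its use for skeleta to \cite{TV}. Our inequalities with degenerate $2$-forms are a smooth version of the integrated maximum principle of \cite{AS}.

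\section{Floer Cohomology in an Action Window}\label{sec:window}

\subsection{Conventions}

Let $S^1=\bbR/\bbZ$. Fix a smooth function $\chi\ge0$ on $S^1$ with integral one, which is symmetric under $t\mapsto1-t$ and positive exactly on $(1/4,3/4)$. Put $\varphi(t)=\int_0^t\chi$. A Hamiltonian $H:S^1\times M\to\bbR$ will always enter Floer's equation as $\chi(t)H_t$. Its vector field is defined by $\omega(\cdot,X_H)=dH$. Let $Z=\bbR\times S^1$, with coordinate $z=s+it$, and let $Z_0=\bbR\times(1/4,3/4)$.

A \emph{capped orbit} $x=(\gamma,w)$ is a one-periodic orbit $\gamma$ together with a disc $w$ whose oriented boundary is $-\gamma$. Caps of equal area are identified. The action is
\[
\cA(x)=\int w^*\omega+\int_0^1\chi(t)H_t(\gamma(t))\,dt .
\]
Inputs sit at $s=+\infty$. A cylinder $u$ with input $x_+=(\gamma_+,w)$ has output $x_-=(\gamma_-,u\#w)$.

Let $\cK$ be a $1$-form on $Z$ with values in functions on $M$, of the form $\chi H_\pm\,dt$ at the two ends. Let $R_\cK$ be its curvature, normalized so that $R_\cK=\chi\,\partial_sH\,ds\wedge dt$ for $\cK=\chi H_{s,t}\,dt$. A solution of $(du-X_\cK)^{0,1}=0$ satisfies
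\begin{equation}\label{energy}
\cA(x_-)-\cA(x_+)=\int_Z\omega(\xi,J\xi)\,ds\,dt-\int_ZR_\cK(u),\qquad \xi=\partial_su-X_\cK(\partial_s).
\end{equation}
We call the left side the \emph{energy} of $u$, and we call $\cK$ \emph{monotone} if $R_\cK\le0$. Identity \eqref{energy} is Stokes' theorem. It therefore remains true when $\omega$ is replaced by a closed, possibly degenerate, $2$-form for which $X_\cK$ is Hamiltonian.

A \emph{window} is an open interval $I$ of length at most one. For non-degenerate $H$, let $CF^I(H)$ be the finite-dimensional $\bbF$-vector space generated by the capped orbits with action in $I$. A solution with monotone data between two such generators has energy less than one, so no sphere can bubble off. The usual construction \cite{FHS,MS} thus gives groups $HF^I(H)$, independent of $J$, with the following properties.
\begin{enumerate}
\item For $H\le H'$ there are functorial continuation maps $HF^I(H)\to HF^I(H')$.
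\item If $I'$ is a window obtained by lowering the endpoints of $I$, there is a map $HF^I\to HF^{I'}$ which commutes with continuation.
\item If $H_0$ is a Morse function, $C^2$-close to a constant and with values in $I$, then $HF^I(H_0)=H^*(M;\bbF)$. Continuation from any such $H_0\le H$ defines $e_H$, which does not depend on $H_0$.
\item Put $\bar H_t=-H_{1-t}$. Then $HF^{-I}(\bar H)$ is dual to $HF^I(H)$, and continuation maps are dual to continuation maps.
\end{enumerate}

\subsection{A Mayer--Vietoris Lemma}

Let $V,V'\subset M$ be disjoint compact submanifolds of codimension zero. Let $H_0$ be a Morse function with no critical point on $\partial V\cup\partial V'$. Assume it is so $C^2$-small that its one-periodic orbits are constant and its flow cannot cover the distance between $V$ and $V'$ in unit time. Let $f_t,f'_t\ge0$ be positive exactly on the interiors of $V$ and $V'$ respectively. Assume that $H_0-f$ and $H_0+f'$ are non-degenerate.

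\begin{lemma}\label{MV}
For every window $I$, the kernel of $HF^I(H_0)\to HF^I(H_0+f')$ is contained in the image of $HF^I(H_0-f)\to HF^I(H_0)$.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{Va}. Consider the square of continuation maps
\[
\begin{array}{ccc}
CF^I(H_0-f)&\longrightarrow&CF^I(H_0)\\
\downarrow&&\downarrow\\
CF^I(H_0-f+f')&\longrightarrow&CF^I(H_0+f'),
\end{array}
\]
together with a monotone homotopy filling it. No closed orbit of these four Hamiltonians meets both $V$ and $V'$. It follows that $H_0-f+f'$ is non-degenerate.

Filter the total complex of the square by action. The associated graded differential counts solutions of zero energy. By \eqref{energy}, these are stationary at an orbit along which the Hamiltonian does not change. They are regular of index zero, so they do not contribute to the homotopy. Thus, on the graded complex, each horizontal map is the identity on the orbits disjoint from $V$ and is zero on the others. The same holds for the vertical maps and $V'$.

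An orbit disjoint from $V\cup V'$ gives a square of isomorphisms. The orbits meeting $V$ cancel in pairs along the vertical maps, and those meeting $V'$ cancel along the horizontal maps. Hence the total complex is acyclic, and
\[
HF^I(H_0-f)\to HF^I(H_0)\oplus HF^I(H_0-f+f')\to HF^I(H_0+f')
\]
is exact. Apply this to pairs of the form $(x,0)$.
\end{proof}

\section{Rescaling along the Divisor}\label{sec:rescale}

In this section we prove Theorem \ref{C}. We identify $M\setminus K$ with the standard disc bundle, so that $r=\kappa$ on $\Sigma$. Note that $m\kappa\le1$.

\subsection{Hamiltonians and Almost Complex Structures}

The \emph{lift} of a compatible almost complex structure $J_\Sigma$ on $\Sigma$ is the structure on $N$ which is $i$ on the fibers and $J_\Sigma$ on the horizontal spaces. It is invariant under multiplication by $\bbC_*$, and it is $\omega$-compatible on $M\setminus K$. If $u$ is holomorphic for a lift, then $v=\pi\circ u$ is $J_\Sigma$-holomorphic and $u$ is a holomorphic section of $v^*N$ \cite[Subsection 3.1]{DF}. The Hamiltonian vector field of $r$ is the rotation $x\mapsto-2\pi ix$.

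Choose $0<r_3<r_2<r_1<\delta<r_0<\kappa$ such that $\{r\le\delta\}$ lies in the interior of $U$. Fix the following functions.
\begin{itemize}
\item $F=F(r)\ge0$ is convex and vanishes near $[0,r_3]$. It equals $r-r_*$ near $[r_2,\kappa]$, for some $r_*\in(r_3,r_2)$. Put $\varrho=F(\kappa)<\kappa$.
\item $h=h(r)\ge0$ vanishes on $[\delta,\kappa]$ and is convex on $[r_1,\delta]$. It equals $\beta-Lr$ near $[r_3,r_1]$, is concave on $[0,r_3]$, and is constant near $0$. Here $L\notin\bbZ$ and $L(r_1-r_3)>10$.
\end{itemize}
Choose $b\in(m\varrho,m\kappa)$, and define the windows
\[
I=(-b,1-b),\qquad I'=I+m\varrho .
\]
Both contain $0$ and lie below $1$.

Let $a:\Sigma\to(-1/2,0)$ be a $C^2$-small Morse function. Let $H_0<0$ be a $C^2$-small Morse function on $M$, with values in $I\cap I'$, which equals $r\,\pi^*a$ near $\{r\ge r_0\}$. Define
\[
G_t=h(r)+p_t .
\]
Here $p_t\ge H_0$ is $C^2$-small, equals $H_0$ on $\{r\ge\delta\}$, vanishes near $\{r_3\le r\le r_1\}$, and makes $G$ non-degenerate. Next define
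\[
G'_t(x)=\begin{cases}G_t(e^{2\pi im\varphi(t)}x)+mF& r(x)\ge r_2,\\ G_t(x)+mF+p'_t& r(x)\le r_2.\end{cases}
\]
Here $p'_t\ge0$ is $C^2$-small, is supported in $\{r_3<r<r_2\}$, and makes $G'$ non-degenerate.

Every closed orbit of $G$ or $G'$ is either \emph{outer}, meaning that it lies in $\{r>r_1\}$, or \emph{inner}, meaning that it lies in $\{r<r_2\}$. The map $\gamma\mapsto e^{-2\pi im\varphi}\gamma$ is a bijection from the outer orbits of $G$ to those of $G'$. The only closed orbits in $\{r\ge r_0\}$ that $G$ or $G'$ has are the critical points of $a$ on $\Sigma$. An outer orbit is close to a constant or to a multiple of a fiber circle, so it bounds a disc in $\{r>r_1\}$.

\begin{lemma}\label{inner}
An inner capped orbit $(\gamma,w)$ of $G$ or $G'$ with $w\cdot\Sigma\ge-m$ has action greater than $1$.
\end{lemma}

\begin{proof}
The quantity $\cA(\gamma,w)-\kappa\,w\cdot\Sigma$ does not depend on $w$, because $[\omega]=\kappa\,\PD[\Sigma]$. The orbit is close to an orbit of $q=h$ or $q=h+mF$. Using a constant cap or a cap in a fiber, we see that this quantity is close to $q-rq'$. On $[0,r_3]$ we have $q-rq'\ge h\ge L(r_1-r_3)>10$. On $[r_3,r_2]$ we have $q-rq'\ge\beta-mr_*>9$. Since $m\kappa\le1$, the claim follows.
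\end{proof}

Consider the open set
\[
\mathcal U=\{(z,x): r(x)<r_2\}\cup\{(z,x):z\in Z_0,\ r_1<r(x)<r_0\}\subset Z\times M .
\]
A family $J_z$ of compatible almost complex structures is \emph{admissible} if it is independent of $s$ for $|s|$ large and, outside $\mathcal U$, is the lift of a family $J_{\Sigma,z}$. For the Floer equations of $G$ and $G'$ we use admissible families independent of $s$.

\subsection{The Weight Filtration}

Let $\psi(r)\ge0$ be non-decreasing, zero near $r=0$, and equal to $r$ near $r=\kappa$. Then $\Omega_\psi=d(\psi\alpha)$ extends to a closed form on $M$. It is dual to $\kappa[\Sigma]$, so $[\Omega_\psi]=[\omega]$. For every lift $J$ we have
\[
\Omega_\psi(\xi,J\xi)\ge0 .
\]
If $c$ is a function on $\Sigma$, the vector field $X_{r\pi^*c}$ is Hamiltonian for $\Omega_\psi$, with Hamiltonian $\psi\,\pi^*c$. We use two such forms:
\begin{itemize}
\item $\Omega_0$, for a function $\psi_0$ supported in $\{r>r_0\}$;
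\item $\Omega_1$, for a function $\psi_1$ which vanishes near $[0,r_2]$ and equals $r$ on $[r_1,\kappa]$.
\end{itemize}
Both satisfy $\Omega(\xi,J_z\xi)\ge0$ for admissible $J_z$.

\begin{definition}
The \emph{weight} $\nu(x)$ of a capped orbit $x=(\gamma,w)$ of $H_0$, $G$ or $G'$ is $\kappa^{-1}$ times its action with respect to $\Omega_0$. If $\gamma$ is not in $\Sigma$, this means $\nu(x)=w\cdot\Sigma$. If $\gamma$ is in $\Sigma$, it means $\nu(x)=w\cdot\Sigma+a(\gamma)$ for $H_0$ and $G$, and $\nu(x)=w\cdot\Sigma+a(\gamma)+m$ for $G'$.
\end{definition}

By \eqref{energy} for $\Omega_0$, a Floer cylinder does not decrease the weight. The same holds for the linear homotopy from $H_0$ to $G$, which is constant on $\{r\ge r_0\}$, provided $J$ is a lift there. So for $j\in\bbZ$, the generators of weight greater than $j-1/2$ span subcomplexes
\[
C^I_j(G)\subset CF^I(G),\qquad C_j^{I'}(G)\subset CF^{I'}(G),\qquad C^{I'}_j(G')\subset CF^{I'}(G').
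\]
By Lemma \ref{inner}, all their generators are outer when $j\ge-m$.

\subsection{The Equation with Marked Points}

Choose disjoint closed discs $D_1,\dots,D_m$ in $(-1,1)\times S^1$, away from the closure of $Z_0$, with centers $z_1,\dots,z_m$. Choose a smooth function $g:Z\to\bbC$ with the following properties.
\begin{enumerate}
\item Its only zeros are the points $z_i$, and near $z_i$ it is a non-zero multiple of $z-z_i$.
\item We have $|g|=1$ outside the discs. On $D_i$, the function $\log|g|$ is a concave function of $\log|z-z_i|$. In particular $|g|\le1$.
\item We have $g=1$ for $s\ge1$, and $g=e^{-2\pi im\varphi(t)}$ for $s\le-1$.
\end{enumerate}
Write $g=e^{\ell+i\vartheta}$ away from its zeros, and put
\[
A=-\frac1{2\pi}\,(d\vartheta+d\ell\circ j),
\]
where $j$ is the complex structure of $Z$. This form vanishes near each $z_i$, so it is smooth on $Z$. It vanishes for $s\ge1$ and equals $m\chi\,dt$ for $s\le-1$. Moreover $dA=\frac1{2\pi}\Delta\ell\,ds\wedge dt\le0$, and $dA$ is supported in the discs.

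For $z\in Z_0$, put $G^g(z,x)=G_t(x/g(z))$ if $r(x)\ge r_2$, and $G^g(z,x)=G_t(x)$ if $r(x)\le r_1$. The two formulas agree on the overlap, because $|g|=1$ on $Z_0$. Let $\sigma(s)$ be non-increasing, equal to $1$ for $s\le-2$ and to $0$ for $s\ge-1$. Our equation is
\begin{equation}\label{eq}
(du-X_\cK)^{0,1}=0,\qquad \cK=\chi\,(G^g+\sigma p')\,dt+F\,A,
\end{equation}
with an admissible $J_z$. Its input is an orbit of $G$ and its output is an orbit of $G'$.

The form $\cK$ is monotone. Indeed, over $Z_0$ and on $\{r\ge r_2\}$ it is, up to a closed form on $Z$, the gauge transform of $\chi G\,dt$ by the rotation $g$. On $\{r\le r_1\}$ the functions $G$ and $F$ Poisson commute. Therefore
\[
R_\cK=F\,dA+\chi\,\sigma'p'\,ds\wedge dt\le0.
\]
The curvature with respect to $\Omega_0$ is $\psi_0\,dA\le0$. So solutions of \eqref{eq} decrease neither the action nor the weight.

\begin{definition}
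A \emph{marked solution} is a solution $u$ of \eqref{eq} with $u(z_i)\in\Sigma$ for all $i$.
\end{definition}

For a marked solution, define the \emph{rescaled map}
\[
\tilde u=u/g:\ \{z: r(u(z))\ge r_2\}\longrightarrow N .
\]
Near $z_i$, the map $u$ is a holomorphic section vanishing at $z_i$. So $\tilde u$ is smooth there. Since $|g|\le1$, we have $r(\tilde u)\le r(u)$.

\begin{lemma}\label{floer}
The map $\tilde u$ solves Floer's equation
$(d\tilde u-\chi X_G\,dt)^{0,1}=0$ for the family $\tilde J_z=g(z)^{-1}_*J_z$. Outside $Z_0$, this family is the lift of $J_{\Sigma,z}$ to all of $N$.
\end{lemma}

\begin{proof}
On $\{r\ge r_2\}$ we have $X_F=-2\pi ix$. Hence
\[
du-X_\cK=g_*(d\tilde u-\chi X_G\,dt)+\Big(\frac{dg}g+2\pi iA\Big)u .
\]
The last term equals $(d\ell-i\,d\ell\circ j)\,u$. It vanishes over $Z_0$. Elsewhere $J_z$ is a lift, and the term is vertical and complex linear.
\end{proof}

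Conversely, if $\gamma$ is an outer orbit of $G$, then $g\gamma(s,t)=g(s,t)\gamma(t)$ is a marked solution. We call it \emph{trivial}. Attaching trivial solutions to caps defines a bijection $\Phi$ from the outer capped orbits of $G$ to those of $G'$. We have
\begin{equation}\label{shift}
\cA(\Phi x)=\cA(x)+m\varrho,\qquad \nu(\Phi x)=\nu(x)+m .
\end{equation}
This is immediate for $\gamma$ in $\Sigma$. Otherwise $g\gamma$ meets $\Sigma$ exactly $m$ times. By Stokes' theorem its area is $m\kappa-m\int\chi\, r(\gamma)\,dt$, while the Hamiltonian term of the action increases by $m\int\chi\,(r(\gamma)-r_*)\,dt$. The sum is $m\varrho$.

The next proposition is the main point of the construction.

\begin{prop}\label{key}
Let $x$ and $x'$ be outer capped orbits of $G$. Let $u$ be a marked solution with input $x$ and output $\Phi x'$. Then
\[
\nu(x')\ge\nu(x),\qquad \cA(x')\ge\cA(x).
\]
If $\cA(x')=\cA(x)$, then $u$ is trivial and $x'=x$.
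\end{prop}

\begin{proof}
Write $x=(\gamma,w)$ and $x'=(\gamma',w')$. The map $\tilde u$ is asymptotic to $\gamma$ at $+\infty$ and to $\gamma'$ at $-\infty$. Let $\Omega=d(\psi\alpha)$ be $\Omega_0$ or $\Omega_1$, extended by zero to $N$. The form $\tilde u^*\Omega$ is supported where $r(u)>r_2$, so it extends by zero to $Z$. We claim that
\begin{equation}\label{stokes}
\int u^*\Omega=\int\tilde u^*\Omega+\int(g\gamma')^*\Omega .
\end{equation}

Suppose first that $\gamma$ and $\gamma'$ avoid $\Sigma$. Each of the three integrals is then the difference of the integrals of $\psi\alpha$ over the two ends, plus $\kappa$ times the intersection number with $\Sigma$. The boundary terms match. The intersection numbers are $u\cdot\Sigma$, $u\cdot\Sigma-m$ and $m$. This proves \eqref{stokes} in that case. The argument applies to any smooth pair $u=g\tilde u$. So the general case follows by pushing the ends of $\tilde u$ slightly off $\Sigma$ and passing to the limit.

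The caps $u\#w$ and $(g\gamma')\#w'$ have the same area, and $[\Omega]=[\omega]$. Thus \eqref{stokes} gives
\[
\int_{w'}\Omega-\int_w\Omega=\int\tilde u^*\Omega .
\]
Now apply \eqref{energy} to $\tilde u$ and $\Omega$, using Lemma \ref{floer}. For $\Omega_0$ we obtain $\nu(x')\ge\nu(x)$.

The field $X_G$ is also Hamiltonian for $\Omega_1$. Its Hamiltonian is $G-\beta$ on $\{r\ge r_1\}$ and $-L\psi_1$ on $\{r\le r_1\}$. An outer orbit bounds a disc in $\{r>r_1\}$, where $\Omega_1=\omega$. Hence every cap of an outer orbit has the same area for both forms. We conclude that
\[
\cA(x')-\cA(x)=\int_Z\Omega_1(\partial_s\tilde u,\tilde J\partial_s\tilde u)\,ds\,dt\ge0 .
\]

If equality holds, then $\partial_s\tilde u=0$ wherever $r(\tilde u)>r_1$. The set on which $\tilde u(s,t)=\gamma(t)$ is then non-empty, open and closed. So $u=g\gamma$.
\end{proof}

\subsection{Transversality and Compactness}

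\begin{lemma}\label{regular}
The following hold for generic admissible almost complex structures.
\begin{enumerate}
\item All Floer cylinders of $G$ and $G'$ are regular.
\item All solutions of \eqref{eq} with outer ends are regular, with any subset of the conditions $u(z_i)\in\Sigma$ imposed. Trivial solutions are regular of index zero as marked solutions.
\item The $J_{z_i}$-holomorphic spheres of area one are regular. Their evaluation map is transverse to evaluation at $z_i$ on the moduli spaces in {\rm(2)}.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (2). Suppose the graph of $u$ meets $\mathcal U$ at a point where $du\ne X_\cK$. There $J$ can be perturbed freely, and the standard argument applies \cite{FHS,MS}.

Suppose there is no such point. The field $X_\cK$ is tangent to the level sets of $r$ near $r_0$, $r_1$ and $r_2$. So the graph cannot enter or leave $\{r<r_2\}$, and over $Z_0$ it cannot enter or leave $\{r_1<r<r_0\}$. Since the ends are outer, two cases remain.

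\emph{Case 1: the graph avoids $\mathcal U$.} Then both ends lie in $\Sigma$, and the equation is linear in the fibers along $u$. The projection $v$ solves Floer's equation on $\Sigma$ for the Hamiltonian $\kappa a$, and it is regular for generic $J_{\Sigma,z}$. Its area is a non-negative integer because $a$ is small, so $d=\deg v^*N\ge0$. The linearized operator is triangular. Its vertical part is a complex linear Cauchy--Riemann operator on a line bundle over the cylinder. The slope is in $(-1,0)$ at the input and in $(m-1,m)$ at the output. So with $m'\le m$ conditions imposed, this operator has complex index $d+m-m'\ge0$. It is therefore surjective.

\emph{Case 2: $du=X_\cK$ on $Z_0$.} Then $u$ agrees with a trivial solution $g\gamma$ on $Z_0$, and hence everywhere by unique continuation. If $\gamma$ lies in $\Sigma$, we are in Case 1. Otherwise, note that the projection of $g\gamma$ is constant near $z_i$. So the vertical part of an element of the kernel of the marked problem is holomorphic near $z_i$ and vanishes at $z_i$. Division by $g$ therefore maps this kernel injectively to the kernel of Floer's linearized operator at the stationary cylinder $\gamma$, which is zero. The zeros of $g$ raise the index by $2m$ and the conditions lower it by $2m$. So the index is zero and $u$ is regular. It stays regular when conditions are dropped.

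The proof of (1) is the same, using the density of regular points \cite{FHS}. In Case 1 the vertical operator has complex index $d\ge0$.

For (3), spheres of area one are simple. If such a sphere meets $\{r<r_2\}$, we perturb $J$ there. Otherwise it is a section of a line bundle of degree $k$ over a simple sphere in $\Sigma$. That bundle has $H^1=0$ and is generated by its sections, and we can perturb $J_{\Sigma,z_i}$. In both cases the universal moduli space is a manifold and its evaluation map is a submersion \cite[Chapters 3 and 6]{MS}. This gives (3).
\end{proof}

\begin{prop}\label{iso}
Counting rigid marked solutions defines an isomorphism of complexes
\[
\Theta:C^I_{-m}(G)\longrightarrow C^{I'}_0(G').
\]
\end{prop}

\begin{proof}
Consider a moduli space of marked solutions of dimension $d\le1$ between generators of these complexes. Their energy is less than $1+m\varrho<2$. Since $\cK$ is monotone, a sequence of such solutions has a subsequence converging to a configuration made of one solution $u_\infty$ of \eqref{eq}, Floer cylinders and spheres. All these pieces have non-negative energy, and none decreases the weight. Hence every intermediate capped orbit has weight greater than $-m-1/2$ and action less than $1$. By Lemma \ref{inner} it is outer. The energy bound allows at most one sphere, and its area is one.

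Suppose there is a sphere, and it is not attached to $u_\infty$ at a marked point. Then $u_\infty$ is a marked solution. By Proposition \ref{key} and \eqref{shift} its energy is at least $m\varrho$. The total energy is then at least $1+m\varrho$, which is impossible.

Suppose that a sphere of class $B$ is attached at $z_i$. Then $u_\infty$ satisfies the other $m-1$ conditions, so it lies in a moduli space of dimension at most $d+2-2c_1(B)$. Requiring a sphere of class $B$ to pass through $u_\infty(z_i)$ changes the dimension by $2c_1(B)-4$. By Lemma \ref{regular}, such configurations form a manifold of dimension at most $d-2<0$. So they do not occur.

Thus only breaking occurs. By Proposition \ref{key} and \eqref{shift}, an intermediate orbit of $G$ is a generator of $C^I_{-m}(G)$, and an intermediate orbit of $G'$ is a generator of $C^{I'}_0(G')$. Standard gluing shows that $\Theta$ is a chain map.

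By \eqref{shift}, $\Phi$ is a bijection between the two sets of generators. By Proposition \ref{key} and Lemma \ref{regular}(2),
\[
\Theta(x)=\pm\Phi x+\text{generators of strictly larger action}.
\]
Hence $\Theta$ is invertible.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Let $\iota:C_0^{I'}(G)\to C^I_{-m}(G)$ be the natural chain map. It sends the generators with action outside $I$ to zero and fixes the others.

\begin{lemma}\label{null}
The map $\Theta\circ\iota:C^{I'}_0(G)\to C_0^{I'}(G')$ is null-homotopic.
\end{lemma}

\begin{proof}
Marked solutions raise the action by at least $m\varrho$. So a generator killed by $\iota$ is not joined to any generator with action in $I'$. Thus $\Theta\circ\iota$ counts all rigid marked solutions between generators of $C_0^{I'}(G)$ and $C_0^{I'}(G')$.

Consider all solutions of \eqref{eq} between these generators, with no conditions at the points $z_i$. They have energy less than one and do not decrease the weight. So their moduli spaces are compact up to breaking at generators of the same two complexes. They are regular by Lemma \ref{regular}. The map $\Theta\circ\iota$ counts those for which $(u(z_1),\dots,u(z_m))$ lies on the cycle $\Sigma^m\subset M^m$.

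We now vary this constraint and keep the equation fixed, as in the construction of the cap product \cite[Chapter 12]{MS}. First replace $\Sigma^m$ by a generic homologous cycle. Then move all the evaluation points to $z_1$. The constraint becomes that $u(z_1)$ lies on the intersection of this cycle with the diagonal. That intersection is dual to $\PD[\Sigma]^m$, so it bounds a generic chain with coefficients in $\bbF$. Each of the three steps gives a chain homotopy, and the last one ends at zero.
\end{proof}

Since $\Theta$ is an isomorphism, $\iota$ induces zero on cohomology.

The generators of $CF^{I'}(H_0)$ are the critical points of $H_0$ with caps of area zero. They are also the generators of $CF^I(H_0)$, and their weights exceed $-1/2$. Therefore $e_G$ factors as
\[
H^*(M;\bbF)\to H\big(C_0^{I'}(G)\big)\xrightarrow{\ \iota_*\ }H\big(C^I_{-m}(G)\big)\to HF^I(G),
\]
and $e_G=0$.

Finally, choose $\eta\in(0,b)$ with $H_0\le-\eta$. On $\{r\ge\delta\}$ we have $G=H_0$. So there is a smooth function $f\ge0$, supported in $U$, with $f-\eta\ge G$. For $H\ge f-\eta$, the map $e_H$ factors through $e_G$. This proves Theorem \ref{C}. \qed

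\section{Intersections of Skeleta}\label{sec:proofs}

\subsection{Proof of Theorem \ref{A}}

Suppose that $K\cap K'=\emptyset$. Choose disjoint compact neighborhoods $V$ and $V'$ of $K$ and $K'$ with smooth boundary. Apply Theorem \ref{C} to their interiors. We obtain $(b,\eta,f)$ and $(b',\eta',f')$ with
\[
b+b'<\frac{m_\bbF(\Sigma)}k+\frac{m_\bbF(\Sigma')}{k'}\le1 .
\]
So $I=(-b',b)$ is a window.

Take $H_0$ as in Lemma \ref{MV}, with $|H_0|<\min(\eta,\eta')$. Enlarge $f$ and $f'$ to generic time-dependent functions satisfying the hypotheses of that lemma.

We have $H_0+f'\ge f'-\eta'$ and $b\le1-b'$. By Theorem \ref{C} for $K'$ and property (2) of Section \ref{sec:window}, the map
\[
HF^I(H_0)\to HF^I(H_0+f')
\]
is zero. In the same way, Theorem \ref{C} for $K$ shows that $HF^{-I}(\bar H_0)\to HF^{-I}(\overline{H_0-f})$ is zero. By duality, the map
\[
HF^I(H_0-f)\to HF^I(H_0)
\]
is zero. Lemma \ref{MV} now gives $H^*(M;\bbF)=HF^I(H_0)=0$, a contradiction.

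For the last statement, note that $\phi(K)$ is a skeleton of the polarization $\phi(\Sigma)$, which has degree $k$. Take $\bbF=\bbF_p$ with $p\mid k$. The hypothesis then reads $2/k\le1$. \qed

\subsection{Proof of Theorem \ref{B}}

Here we use the full Floer complex. In case (b) it is defined classically \cite{MS}. In case (a) it is defined by virtual counts \cite{FOOO,Pa}, and these agree with the geometric counts on moduli spaces that are regular and contain no sphere components. In both cases, the subquotient of the full complex in a window $I$ therefore computes $HF^I$.

Let $c(H)$ be the supremum of the numbers $\lambda$ such that the unit is represented by a Floer cocycle of $H$ whose terms all have action at least $\lambda$. This is the spectral invariant of the unit, in cohomological signs. It is continuous and monotone in $H$, and it is superadditive under composition of flows \cite{EP,FOOO}. For an autonomous function $f$, put
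\[
\zeta(f)=\lim_{l\to\infty}c(lf)/l .
\]
Superadditivity gives $\zeta(f)\ge c(f)$. In these signs, a compact set $Y$ is \emph{heavy} if $\zeta(f)\le\max_Yf$ for all $f$.

In both cases of the theorem we have $m_\bbF(\Sigma)\le k$. Let $Y$ be a compact set disjoint from $K$, and apply Theorem \ref{C} with $U=M\setminus Y$. Let $H\ge f$ be non-degenerate. The unit has a representative, obtained by continuation from a small Morse function, whose terms have action greater than $-b$. Its image in the window $(-b,1-b)$ is exact. After subtracting a coboundary, all remaining terms have action at least $1-b$. Thus $c(H)\ge1-b$. Letting $H$ tend to $f$, we get
\[
\zeta(f)\ge c(f)\ge1-b>0=\max_Yf .
\]
So $Y$ is not heavy.

For the remaining claims in case (a), we use three known results over $\bbQ$.
\begin{itemize}
\item A compact set is heavy if and only if its relative symplectic cohomology over the Novikov field is non-zero \cite{MSV}.
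\item The union of two Poisson commuting compact sets which are not heavy is not heavy \cite{MSV}.
\item A stably displaceable compact set has zero relative symplectic cohomology over the Novikov field \cite{Va2}.
\end{itemize}
The first shows that $K$ is $SH$-full. If $K$ were stably displaceable, then so would be $\{r\le\delta\}$ for small $\delta$, and this set would not be heavy. It Poisson commutes with $\{r\ge\delta\}$, which is not heavy either. Their union is $M$, which is heavy. This contradiction completes the proof. \qed

\begin{thebibliography}{FOOO}

\bibitem[AS]{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem[BKK]{BKK} J. Bae, J. Kang and S. Kim, \emph{Rabinowitz Floer homology for prequantization bundles and Floer Gysin sequence}, arXiv:2311.17866.

\bibitem[Bi]{Bi} P. Biran, \emph{Lagrangian barriers and symplectic embeddings}, Geom. Funct. Anal. 11 (2001).

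\bibitem[BC]{BC} P. Biran and K. Cieliebak, \emph{Symplectic topology on subcritical manifolds}, Comment. Math. Helv. 76 (2001).

\bibitem[BSV]{BSV} M. S. Borman, N. Sheridan and U. Varolgunes, \emph{Quantum cohomology as a deformation of symplectic cohomology}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[DF]{DF} A. Daemi and K. Fukaya, \emph{Monotone Lagrangian Floer theory in smooth divisor complements: I}, arXiv:1808.08915.

\bibitem[DL]{DL} L. Diogo and S. Lisi, \emph{Symplectic homology of complements of smooth divisors}, J. Topol. 12 (2019).

\bibitem[Do]{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem[EP]{EP} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).

\bibitem[FHS]{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).

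\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem[Gi]{Gi} E. Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. 13 (2017).

\bibitem[JK]{JK} H. Jo and J. Kang, \emph{Biran decomposition and relative symplectic cohomology}, arXiv:2610.01334.

\bibitem[MSV]{MSV} C. Y. Mak, Y. Sun and U. Varolgunes, \emph{A characterization of heaviness in terms of relative symplectic cohomology}, J. Topol. 17 (2024).

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Op]{Op} E. Opshtein, \emph{Singular polarizations and ellipsoid packings}, Int. Math. Res. Not. (2013).

\bibitem[Pa]{Pa} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

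\bibitem[Ri]{Ri} A. Ritter, \emph{Floer theory for negative line bundles via Gromov--Witten invariants}, Adv. Math. 262 (2014).

\bibitem[Su]{Su} Y. Sun, \emph{Index-bounded relative symplectic cohomology}, Algebr. Geom. Topol. 24 (2024).

\bibitem[TV]{TV} D. Tonkonog and U. Varolgunes, \emph{Super-rigidity of certain skeleta using relative symplectic cohomology}, arXiv:2003.07486.

\bibitem[Va1]{Va} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).

\bibitem[Va2]{Va2} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Ph.D. thesis, MIT, 2018.

\end{thebibliography}

\end{document}
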